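\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\g}{\mathfrak{g}}

\title{Bounded classes of special groups \\ and $p$-adic simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Over a non-Archimedean valued field, every cohomology class of a group of type $F_\infty$ is bounded. We determine which classes are bounded over the reals, in every degree, for all virtually compact special groups. They are exactly the classes pulled back from the orbit space of the classifying space for the family of finitely generated abelian subgroups. This is a version of Mineyev's theorem for a large class of groups with intersecting flats.

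For finite-index subgroups of right-angled Coxeter groups, the answer is computed by an explicit finite-dimensional chain complex. In particular, positivity of the simplicial volume of a Davis manifold is decidable in every dimension. We also show that if a closed aspherical manifold with virtually compact special fundamental group has zero simplicial volume, then its stable $p$-adic simplicial volume vanishes for every prime $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a discrete group and $\mathbb{K}$ a valued field. A class in $H^n(G, \mathbb{K})$ is \emph{bounded} if it lies in the image of the comparison map $c^n : H^n_b(G, \mathbb{K}) \to H^n(G, \mathbb{K})$. For non-Archimedean $\mathbb{K}$, Fournier-Facio \cite{FF} showed that $c^n$ is an isomorphism whenever $G$ is of type $F_\infty$. Behind this lies the ultrametric inequality, which allows one to cut a simplex into any number of pieces at no cost. The same observation gives excision and a Mayer--Vietoris sequence, both of which fail over $\R$. \\

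Over $\R$, identifying the bounded classes is a basic problem. For instance, the top class of a closed oriented aspherical manifold $M$ is bounded if and only if the simplicial volume $\|M\|$ is positive \cite{Grom}. There is one main source of positive results: Mineyev proved that every class of degree at least $2$ of a hyperbolic group is bounded \cite{Min}, and this extends to relatively hyperbolic pairs \cite{MY, Fra}. There is also one main obstruction, which comes from amenable subgroups. We only need it for abelian ones.

\begin{definition}
Let $\Omega_G := \bigsqcup_A G/A$, where $A$ runs over the finitely generated abelian subgroups of $G$. We denote by $H^\A_\bullet(G, R)$ the homology of the complex of coinvariants $R[\Omega_G^{\bullet+1}]_G$, and by $H_\A^\bullet(G, R)$ the corresponding cohomology.
\end{definition}

This is the (co)homology of the orbit space of the classifying space for the family of such subgroups. The free orbit $G \subset \Omega_G$ induces maps $H_\bullet(G, R) \to H^\A_\bullet(G, R)$ and $H_\A^\bullet(G, R) \to H^\bullet(G, R)$. Every bounded real class comes from $H^\bullet_\A(G, \R)$. This is the mechanism behind Gromov's Vanishing Theorem for amenable covers \cite{Grom, LS}. It is stronger than asking that the class vanish on abelian subgroups, as the top class of a graph manifold shows. \\

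Our main result is that there is no other obstruction for \emph{virtually compact special} groups, namely those that are virtually the fundamental group of a compact special cube complex \cite{HW}. This class contains right-angled Artin and Coxeter groups and all cubulated hyperbolic groups \cite{Agol}, and it is closed under direct products. Many of its members are not hyperbolic relative to any collection of proper subgroups.

\begin{theorem}
\label{main}
Let $G$ be a virtually compact special group and $n \geq 0$.
\begin{enumerate}
\item A class in $H^n(G, \R)$ is bounded if and only if it lies in the image of $H^n_\A(G, \R)$.
\item A class in $H_n(G, \R)$ has zero $\ell^1$-seminorm if and only if it maps to zero in $H_n^\A(G, \R)$.
\end{enumerate}
In particular, both subspaces are defined over $\Q$.
\end{theorem}

The theorem reduces to finite-index subgroups of right-angled Coxeter groups. For these we obtain a finite model, which makes up for the lack of a Mayer--Vietoris sequence as far as the comparison map is concerned.

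\begin{theorem}
\label{main_cox}
Let $W$ be a right-angled Coxeter group with Davis complex $X$. Let $\Gamma \leq [W, W]$ be a finite-index normal subgroup of $W$, and $Y := \Gamma \backslash X$. There is an explicit finite-dimensional rational chain complex $\E \supseteq C_\bullet(Y, \Q)$ (Definition \ref{def_E}) such that the following are equivalent for every $z \in H_n(\Gamma, \R) = H_n(Y, \R)$:
\begin{enumerate}
\item $z$ has zero $\ell^1$-seminorm.
\item $z$ maps to zero in $H_n(\E \otimes \R)$.
\item $z$ maps to zero in $H_n^\A(\Gamma, \R)$.
\end{enumerate}
\end{theorem}

When $\Gamma = [W, W]$ and the nerve of $W$ is a flag triangulation of a sphere, $Y$ is the \emph{Davis manifold} of that triangulation. Milizia \cite{Mil} posed the problem of characterizing the Davis manifolds with positive simplicial volume, and solved it in dimension $3$. In higher dimensions no way of deciding positivity was known, and a single four-dimensional example left open in \cite{Mil} is the subject of the recent paper \cite{LW}.

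\begin{corollary}
\label{cor_davis}
There is an algorithm that takes as input a flag triangulation of a sphere, of any dimension, and decides whether its Davis manifold has positive simplicial volume.
\end{corollary}

In degree $2$ the criterion takes a simple form. See \cite{FS} for earlier results on boundedness in this degree, and for its relation to the geometry of central extensions.

\begin{corollary}
\label{cor_two}
Let $G$ be a virtually compact special group. A class in $H^2(G, \R)$ is bounded if and only if it restricts to zero on every subgroup isomorphic to $\Z^2$.
\end{corollary}

Our last result returns to the non-Archimedean setting. It is shown in \cite[Section 10]{FF} that the simplicial volume dual to non-Archimedean bounded cohomology is constant. The interesting invariants are instead those of Kionke and L\"oh \cite{KL}: for $R = \Z_p$ or $\Q_p$, the number $\|M\|_R$ is the infimum of $\sum |a_i|_p$ over all fundamental cycles $\sum a_i \sigma_i$ with coefficients in $R$. They bound Betti numbers from above. We show that, for special groups, vanishing at the real place forces stable vanishing at every prime.

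\begin{theorem}
\label{main_p}
Let $M$ be a closed oriented aspherical manifold whose fundamental group is virtually compact special. Let $M_j \to M$ be a tower of regular covers of finite degree $d_j$, with $\bigcap_j \pi_1(M_j) = \{1\}$. Then $\|M\| = 0$ if and only if there is an integer $N \geq 1$ such that the classes $N [M_j]$ are represented by integral cycles of $\ell^1$-norm $o(d_j)$. In this case
$$\frac{\|M_j\|_{\Q_p}}{d_j} \to 0 \ \text{ for every prime } p, \qquad \frac{\|M_j\|_{\Z_p}}{d_j} \to 0 \ \text{ for every prime } p \nmid N.$$
\end{theorem}

By \cite[Theorem 1.2]{KL}, the Betti numbers of $M_j$ over $\Q$, and over $\mathbb{F}_p$ for $p \nmid N$, are then $o(d_j)$. So $\chi(M) = 0$, in line with a question of Gromov; see \cite{LMR, BFR} for other cases of it. Integral approximation of simplicial volume is known for aspherical $3$-manifolds \cite{FLMQ}, and its vanishing version for aspherical manifolds with small amenable covers \cite{LMS}. We do not know whether one can always take $N = 1$. \\

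The proof of Theorem \ref{main_cox} has two parts. We first cut each simplex into a bounded number of \emph{boxes}, which are products of paths of arbitrary length. Over a non-Archimedean field a box would already be bounded. Over $\R$ we then replace each long path by a short one, at the price of some closed loops. The point is to do this almost additively, using only the generators that occur in the path, so that it can be done in all factors of a box at once.

Several ingredients have precursors. Our flat tuples are a cubical analogue of the aligned chains of Bucher--Monod \cite{BM} and the flatmates of Monod \cite{Mon}. Our normal paths are a variant of the lexicographic normal form of Anisimov--Knuth \cite{AK}. The shortening of paths is modelled on the quasimorphisms of Brooks and Rolli \cite{Brooks, Rolli}. The F{\o}lner argument in the last section is of the kind used in \cite{FLMQ, LMS}. \\

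\textbf{Outline.} Section \ref{s_prel} collects the preliminaries. Section \ref{s_box} carries out the subdivision into boxes. In Section \ref{s_model} we construct $\E$ and prove Theorem \ref{main_cox}. Theorem \ref{main} and the two corollaries are proved in Section \ref{s_special}, and Theorem \ref{main_p} in Section \ref{s_padic}.

\section{Preliminaries}
\label{s_prel}

\textbf{Notations and conventions.} For a set $\Omega$, we write $C_n(\Omega)$ for the free module on $\Omega^{n+1}$, with the usual boundary map. For a CW complex, $C_\bullet$ denotes cellular chains. These modules carry the $\ell^1$-norm, and a chain map is \emph{bounded} if it is bounded in each degree. A real homology class is \emph{null} if its $\ell^1$-seminorm is zero. Acyclic means that reduced homology vanishes.

We use the Acyclic Carrier Theorem with the following addition. Its proof builds chain maps and homotopies one degree at a time, by filling cycles in the carriers. If in each degree the carriers fall into finitely many combinatorial types, then the fillings can be chosen of uniformly bounded norm, and the resulting maps are bounded.

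\subsection{Null classes}

A homomorphism $G \to G'$ induces an equivariant map $\Omega_G \to \Omega_{G'}$, so $H^\A_\bullet$ is functorial. It can be computed from any $G$-set in which all stabilizers are finitely generated abelian and every such subgroup fixes a point. Indeed, two such sets admit equivariant maps in both directions, and any two equivariant maps induce equivariantly homotopic chain maps.

\begin{lemma}
\label{lem_null}
Let $G$ be a group.
\begin{enumerate}
\item If $z \in H_n(G, \R)$ maps to zero in $H^\A_n(G, \R)$, then $z$ is null.
\item If $H_n(G, \R)$ is finite-dimensional, then a class in $H^n(G, \R)$ is bounded if and only if it vanishes on all null classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Omega_G$ has amenable stabilizers, every bounded class is represented by an invariant bounded cocycle on $\Omega_G$ \cite[Chapter 4]{Frig}. So all bounded classes vanish on $z$, and $z$ is null by duality \cite[Lemma 6.1]{Frig}.

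A bounded class clearly vanishes on null classes. Conversely, a functional on a finite-dimensional space that vanishes on the kernel of a seminorm is continuous for it. By Hahn--Banach it extends from cycles to a bounded cochain, which is a cocycle because it vanishes on boundaries.
\end{proof}

\subsection{Right-angled Coxeter groups}
\label{ss_racg}

Let $W$ be a right-angled Coxeter group with finite generating set $S$. Its Davis complex $X$ is a CAT(0) cube complex with vertex set $W$, in which the edge $\{x, xs\}$ has \emph{label} $s$ \cite{Davis}. Geodesics and convexity refer to the $1$-skeleton. We call the hyperplanes \emph{walls}. All edges dual to a wall have the same label, and a geodesic crosses exactly the walls that separate its endpoints.

Two subsets of $S$ are \emph{orthogonal} if they are disjoint and commute elementwise. We write $J^\perp$ for the largest subset orthogonal to $J$. Walls that cross have orthogonal labels. So the walls with label $s$, or \emph{$s$-walls}, are pairwise disjoint and are dual to a tree $T_s$. We let $\pi_s : W \to T_s$ be the projection.

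For $J \subseteq S$, the subgroup $W_J$ spans a convex subcomplex $X_J$, whose translates we call \emph{cosets}. We use the following standard facts; for (G2) see \cite[Section 5.3]{AB}.

\begin{itemize}
\item[(G1)] Every vertex $x$ has a unique closest vertex $\g_C(x)$ in a convex subcomplex $C$, its \emph{gate}. The walls separating $x$ from $\g_C(x)$ are those separating $x$ from $C$, and all vertices on a geodesic from $x$ to $\g_C(x)$ have the same gate. The walls separating $\g_C(x)$ from $\g_C(y)$ are those that cross $C$ and separate $x$ from $y$.
\item[(G2)] If $C$ and $C'$ are cosets, then so is $\g_C(C')$. A wall crosses it if and only if it crosses both $C$ and $C'$.
\item[(G3)] Call two geodesics \emph{parallel} if they cross the same walls, in the same order and direction. If $\gamma$ starts at $x$ and has label set $J$, then the geodesics parallel to $\gamma$ are the paths with the same sequence of labels that start in $xW_{J^\perp}$.
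\end{itemize}

\section{Subdividing simplices into boxes}
\label{s_box}

\subsection{The box complex}

\begin{definition}
Let $\gamma_1, \ldots, \gamma_k$, with $k \geq 0$, be geodesics of positive length that start at a common vertex and have pairwise orthogonal label sets. They span a subcomplex $\gamma_1 \times \cdots \times \gamma_k$ of $X$, which we call a \emph{box}. A \emph{marking} consists of a set $V_i$ of vertices of each factor $\gamma_i$, containing its two endpoints.
\end{definition}

The chosen corner and the order of the factors are not part of the data. To a marked box we associate the product of simplices $\Delta(V_1) \times \cdots \times \Delta(V_k)$. The face given by non-empty subsets $V_i' \subseteq V_i$ is again associated to a marked box: replace $\gamma_i$ by the subpath spanned by $V_i'$, and omit the factors that become points. These polytopes are the cells of a regular CW complex $\B$ with vertex set $W$, on which $W$ acts.

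There is an equivariant chain map $\iota : C_\bullet(\B) \to C_\bullet(X)$. On a factor $\Delta(V_i)$ it sends a vertex to itself, an edge to the subpath joining its endpoints, and higher simplices to zero. On a cell it is the product of these maps. The goal of this section is the following.

\begin{proposition}
\label{prop_box}
There is a bounded $W$-equivariant chain map $\beta : C_\bullet(W, \Q) \to C_\bullet(\B, \Q)$ that is the identity in degree $0$.
\end{proposition}

\subsection{Flat tuples and frames}

\begin{definition}
A finite set $F \subset W$ is \emph{flat} if $\pi_s(F)$ spans a segment of $T_s$, possibly a point, for every $s \in S$. A \emph{frame} on $F$ is an orientation of each of these segments that is not a point.
\end{definition}

Subsets of a flat set are flat and inherit frames. The convex hull of a flat set spans the same segments, so it is flat and has the same frames. Let $\F_\bullet \subseteq C_\bullet(W, \Q)$ be the subcomplex spanned by the flat tuples, and let $\F^{\mathrm{fr}}_\bullet$ be the complex with basis the flat tuples equipped with a frame.

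\begin{lemma}
\label{lem_flat}
There is a bounded equivariant chain map $C_\bullet(W, \Q) \to \F^{\mathrm{fr}}_\bullet$ that is the identity in degree $0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the median subalgebra of $W$ generated by an $(n+1)$-tuple. Its size is bounded in terms of $n$. It is the vertex set of a CAT(0) cube complex $|\Pi|$, whose walls are the non-trivial partitions of $\Pi$ induced by walls of $X$ \cite{Roller}. We claim that the complex $\F_\bullet(\Pi)$ of flat tuples in $\Pi$ is acyclic.

The vertex set of a cube of $|\Pi|$ is flat. Indeed, two walls of $X$ that induce different non-trivial partitions of the cube cross, so each $\pi_s$ takes at most two values on it. This gives a chain map $C_\bullet(|\Pi|) \to \F_\bullet(\Pi)$, carried by the tuples in each cube. There is also a chain map in the other direction, carried by convex hulls in $|\Pi|$. The hull of a flat tuple is flat, so the tuples in it form an acyclic subcomplex of $\F_\bullet(\Pi)$. These subcomplexes carry both the composition of our two maps and the identity of $\F_\bullet(\Pi)$, which are therefore homotopic. As $|\Pi|$ is contractible, the claim follows.

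The group $W$ acts freely on tuples, so the carriers $\F_\bullet(\Pi)$ give a bounded equivariant chain map $C_\bullet(W, \Q) \to \F_\bullet$. Now send each flat tuple to the average of its framings. This is a chain map $\F_\bullet \to \F_\bullet^{\mathrm{fr}}$ of norm $1$, because the uniform measure on frames restricts to the uniform measure on the frames of a face.
\end{proof}

\subsection{Normal paths}

Fix a total order on $S$. Let $I$ be a finite convex subcomplex of $X$ whose vertex set is flat and framed; we call $I$ a \emph{framed flat}. Every wall $w$ crossing $I$ has a negative and a positive side, and those with a given label are linearly ordered from negative to positive. If $w$ has label $s$, let $N(w)$ be the coset of $X_{\{s\}^\perp}$ that runs along the negative side of $w$. A wall crosses $N(w)$ if and only if it crosses $w$.

We define the \emph{normal path} between two vertices $p, q \in I$ by induction on the number of labels of the walls separating them. Let $s$ be the largest of these labels, and let $w_a < \cdots < w_b$ be the $s$-walls separating $p$ from $q$. Name the vertices so that $p$ is on their negative side. Set
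$$p_i := \g_{N(w_i)}(p), \qquad p_i' := p_i s.$$
The normal path visits $p, p_a, p_a', \ldots, p_b, p_b', q$ in this order. It joins $p_i$ to $p_i'$ by an edge, and the other consecutive pairs by normal paths.

In terms of walls, it first crosses the walls that separate $p$ from $w_a$, then $w_a$, then the remaining walls that separate $p$ from $w_{a+1}$, and so on. A wall that separates $p$ from $w_i$ also separates $p$ from the whole positive side of $w_i$. So the path is a geodesic, it lies in $I$, and the intermediate paths only use labels smaller than $s$. Normal paths in a convex subcomplex of $I$, with the restricted frame, are normal in $I$.

\begin{lemma}
\label{lem_normal}
Subpaths of normal paths are normal. Two normal paths that cross the same set of walls are parallel, and a geodesic in $I$ parallel to a normal path is normal.
\end{lemma}

\begin{proof}
By (G1), a vertex of the path that precedes $p_i$ has gate $p_i$ in $N(w_i)$. This gives the first statement, by induction on the number of labels. The order in which a normal path crosses its walls depends only on their nesting, their labels and the frame. This gives the other two.
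\end{proof}

So the marked boxes in $I$ whose factors are normal form a subcomplex $\B(I)$ of $\B$. The next lemma says that two normal paths are parallel away from a bounded number of places.

\begin{lemma}
\label{lem_parallel}
Let $w_a < \cdots < w_b$ be consecutive $s$-walls of $I$, and let $p, o \in I$ be on the negative side of $w_a$. Define $p_i, p_i'$ as above, and $o_i, o_i'$ in the same way. Let $D_i$ be the set of walls separating $p_i$ from $o_i$.
\begin{enumerate}
\item We have $D_i \neq D_{i+1}$ for at most $|S|$ indices $i$.
\item If $i < j$ and $D_i = D_j$, then the normal paths from $p_i'$ to $p_j$ and from $o_i'$ to $o_j$ are parallel.
\end{enumerate}
\end{lemma}

\begin{proof}
By (G1), $D_i$ consists of the walls that cross $w_i$ and separate $p$ from $o$. Such a wall also crosses $w_a$. So $D_i$ is the set of walls in $D_a$ that cross the coset $C_i := \g_{N(w_a)}(N(w_i))$, by (G2). Every geodesic from $N(w_{i+1})$ to $N(w_a)$ passes through $N(w_i)$, hence $C_{i+1} \subseteq C_i$. A nested sequence of cosets has at most $|S|$ strict inclusions, which proves the first item.

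The two paths in the second item cross the walls that separate $p_i'$, respectively $o_i'$, from $N(w_j)$. A wall that separates only one of these vertices from $N(w_j)$ belongs to $D_i$. It does not cross $w_j$, so it does not belong to $D_j$. As $D_i = D_j$, there is no such wall, and Lemma \ref{lem_normal} applies.
\end{proof}

\subsection{Filling cycles}

\begin{lemma}
\label{lem_fill}
For all $n, m \geq 0$ there is a constant $C = C(n, m, |S|)$ such that, for every framed flat $I$, every reduced integral $n$-cycle $c$ in $\B(I)$ with $\|c\|_1 \leq m$ bounds an integral chain in $\B(I)$ of norm at most $C$.
\end{lemma}

\begin{proof}
We argue by induction on the number of labels that occur in $I$, for all $n$ and $m$ at once. In this proof, bounded means bounded in terms of $n$, $m$ and $|S|$. The statement is clear if $I$ is a point. It is also clear if $n = 0$, since any two vertices are joined by an edge of $\B(I)$.

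So let $n \geq 1$, let $s$ be the largest label in $I$, and let $w_1 < \cdots < w_r$ be the $s$-walls of $I$. Choose $o \in I$ on the negative side of $w_1$. A cell has at most one factor that contains an edge labelled $s$; we call it the \emph{$s$-factor}. \\

\emph{Step 1: choosing where to cut.} Consider a cell of $c$ with an $s$-factor. Realize this factor as a normal path $\gamma$ in the box, with negative endpoint $p$. Select the index $i$ whenever $w_i$ is the first or the last $s$-wall between two consecutive marks of $\gamma$. Also select $i$ and $i+1$ whenever $\gamma$ crosses $w_i$ and $w_{i+1}$, and $D_i \neq D_{i+1}$ in the notation of Lemma \ref{lem_parallel}. Let $\Sigma$ be the set of indices selected for some cell of $c$. It has bounded size.

We call the following paths \emph{standard}:
\begin{itemize}
\item the edge from $o_i$ to $o_i'$, for $i \in \Sigma$;
\item the normal path from $o_i'$ to $o_j$, for consecutive elements $i < j$ of $\Sigma$ with $j > i+1$.
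\end{itemize}
Each $s$-wall is crossed by at most one standard path. Let $\B' \subseteq \B(I)$ consist of the cells without an $s$-factor, together with the cells whose $s$-factor is parallel to a standard path and is marked only at its endpoints. This is a subcomplex. \\

\emph{Step 2: cutting.} Let $Z$ be the subcomplex formed by the cells of $c$ and their faces. For a cell $B$ of $Z$, let $B^+$ be the closed cell obtained by adding, as marks of the $s$-factor, the endpoints of its edges dual to $w_i$ for $i \in \Sigma$. If there is no $s$-factor, then $B^+$ is the closure of $B$. The assignment $B \mapsto B^+$ is monotone, and $B^+$ has a bounded number of faces.

We claim that a subpath between consecutive marks of $B^+$ either has no edge labelled $s$, or is parallel to a standard path. It suffices to check this for the cells of $c$, since passing to a face only deletes old marks. Suppose that the subpath crosses $w_l$. If $l \in \Sigma$, then it is the edge dual to $w_l$. Otherwise, let $i < l < j$ be the neighbours of $l$ in $\Sigma$. By the first selection rule, $\gamma$ crosses $w_i$ and $w_j$ and has no old mark between them. So the subpath goes from $p_i'$ to $p_j$. By the second rule $D_i = D_j$, and the claim follows from Lemma \ref{lem_parallel}.

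Thus, in the $s$-factor, $B^+ \cap \B'$ is a row of disjoint simplices, each joined to the next by one edge. In the other factors it is a full simplex. So $B^+ \cap \B'$ is contractible. The carriers $B^+ \cap \B'$ give a chain map $C_\bullet(Z) \to C_\bullet(\B')$, and the carriers $B^+$ give a homotopy from it to the inclusion. Both are bounded. Hence, after changing $c$ by the boundary of a bounded chain, we may assume that $c$ lies in $\B'$. \\

\emph{Step 3: filling.} Let $\lambda$ be a standard path, with initial vertex $x$ and label set $J$. Set $I_\lambda := I \cap xX_{J^\perp}$. This is a framed flat in which $s$ does not occur, and $\lambda \times I_\lambda \subseteq I$ by convexity. By (G3), the cells of $\B'$ with $s$-factor parallel to $\lambda$ are the products $\lambda \times B$, where $B$ is a cell of $\B(I_\lambda)$. So
$$c = c_0 + \sum_\lambda \lambda \times b_\lambda,$$
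where the cells of $c_0$ have no $s$-factor, and $b_\lambda$ is an $(n-1)$-chain in $\B(I_\lambda)$.

We have $\partial(\lambda \times b) = b' - b - \lambda \times \partial b$, where $b'$ is the parallel copy of $b$ at the far end of $\lambda$. Since $c$ is a cycle, so is each $b_\lambda$. If $n = 1$, then the augmentation of $b_\lambda$ is the algebraic number of times that the cycle $\iota(c)$ crosses an $s$-wall of $\lambda$, which is zero. By induction, $b_\lambda = \partial a_\lambda$ for a bounded chain $a_\lambda$ in $\B(I_\lambda)$.

The cycle $c + \sum_\lambda \partial(\lambda \times a_\lambda)$ is bounded, and none of its cells has an $s$-factor. It is therefore a sum of cycles, each supported in one of the pieces into which the $s$-walls cut $I$. These pieces are framed flats in which $s$ does not occur, so we conclude by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_box}]
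By Lemma \ref{lem_flat}, it suffices to construct a bounded equivariant chain map $\F_\bullet^{\mathrm{fr}} \to C_\bullet(\B, \Q)$. We do so by induction on the degree, sending each framed tuple to an integral chain in $\B(I)$, where $I$ is its convex hull. Given a framed tuple, the image of its boundary is already defined, and is a reduced integral cycle of bounded norm in $\B(I)$. Fill it using Lemma \ref{lem_fill}. As $W$ acts freely on framed tuples, we can make one choice in each orbit and extend equivariantly.
\end{proof}

\section{A finite model}
\label{s_model}

In this section, $\Gamma \leq [W, W]$ is a finite-index normal subgroup of $W$, and coefficients are rational unless stated otherwise. The group $\Gamma$ acts freely on $X$, and $Y = \Gamma \backslash X$ is a finite cube complex with vertex set $Q := W/\Gamma$. For $J \subseteq S$, let $\Gamma_J := \Gamma \cap W_J$, and let $Q_J \leq Q$ be the image of $W_J$. Let $G_J$ be the $1$-skeleton of $\Gamma_J \backslash X_J \subseteq Y$, that is, the Cayley graph of $Q_J$. A bar denotes projection from $X$ to $Y$.

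\subsection{The complex $\E$}

For each non-empty $J \subseteq S$ we define a $Q_J$-module $P_J$. If $J = \{s\}$, then $G_J$ is a single edge $e_s$ from $1$ to $s$, and $P_J := C_1(G_J)$, placed in degree $1$. If $|J| \geq 2$, then $P_J$ is the space of $1$-cycles of $G_J$, placed in degree $2$.

\begin{definition}
\label{def_E}
For $J \subseteq S$, let
$$\E_J := \bigoplus_{\{J_1, \ldots, J_k\}} \Q[Q_J] \otimes_{Q_{J_1} \times \cdots \times Q_{J_k}} (P_{J_1} \otimes \cdots \otimes P_{J_k}).$$
The sum runs over all families, including the empty one, of pairwise orthogonal non-empty subsets of $J$. Factors are reordered with the usual sign rule. We set $\E := \E_S$.
\end{definition}

Each $\E_J$ is a $Q_J$-submodule of $\E$. If $J$ and $J'$ are orthogonal, then $Q_J$ and $Q_{J'}$ commute, so there is a product
$$\E_J \otimes \E_{J'} \to \E_{J \cup J'} : (q \otimes p) \otimes (q' \otimes p') \mapsto qq' \otimes (p \otimes p').$$
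It is equivariant, associative, graded commutative and compatible with inclusions. The summands of $\E_J$ in which all the $J_i$ are singletons form $C_\bullet(\Gamma_J \backslash X_J)$.

Define $\partial e_s := s - 1$. For $|J| \geq 2$, let $\partial : P_J \to \E_J$ be the inclusion of cycles into $C_1(G_J)$. These maps are equivariant, so they extend to $\E$ by $Q$-linearity and the Leibniz rule. This makes $\E$ a finite-dimensional chain complex containing $C_\bullet(Y)$.

Informally, $\E$ is obtained from $Y$ by filling each cycle of each graph $G_J$ with a disc, in all parallel copies and all products. The discs for different sets $J$ are kept distinct, even when they fill the same cycle.

\subsection{Shortening paths}

The edges of $Y$ with labels in $J$ form a disjoint union of translates of $G_J$. For $|J| \geq 2$, the space of $1$-cycles of this graph is the summand $\Q[Q] \otimes_{Q_J} P_J$ of $\E$. For such a cycle $\ell$, we write $\kappa_J(\ell)$ for the corresponding element of degree $2$, so that $\partial \kappa_J(\ell) = \ell$. For $|J| \leq 1$ there are no non-zero cycles, and we set $\kappa_J = 0$.

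Let $u$ be an oriented geodesic in $X$ whose label set is exactly $J$. The $1$-chain $\bar u$ lies in one translate of $G_J$. Let $\sigma(u)$ be the unique $1$-chain in this translate that has the same boundary as $\bar u$ and is orthogonal to all cycles, for the inner product in which the edges are orthonormal. It depends only on $J$ and on the endpoints of $\bar u$. So $\sigma$ takes finitely many values.

\begin{lemma}
\label{lem_h}
There is a map $h$, from oriented geodesics in $X$ to elements of degree $2$ of $\E$, with the following properties.
\begin{enumerate}
\item $h$ is $W$-equivariant, and changes sign when the orientation is reversed.
\item $\partial h(\gamma) = \bar\gamma - \sigma(\gamma)$.
\item If $\gamma \subseteq X_J$, then $h(\gamma) \in \E_J$.
\item The elements $h(\gamma' \gamma'') - h(\gamma') - h(\gamma'')$, where the concatenation $\gamma' \gamma''$ is a geodesic, form a finite set.
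\end{enumerate}
\end{lemma}

\begin{proof}
For $K \subseteq S$, let $\ell_K(\gamma) := \sum_u (\bar u - \sigma(u))$, where $u$ runs over the maximal subpaths of $\gamma$ of positive length all of whose labels lie in $K$. This is a $1$-cycle with labels in $K$. Set
$$\ell^\circ_J(\gamma) := \sum_{K \subseteq J} (-1)^{|J \setminus K|} \ell_K(\gamma), \qquad h(\gamma) := \sum_{J \subseteq S} \kappa_J(\ell^\circ_J(\gamma)).$$
The first item is clear. By M\"obius inversion, $\partial h(\gamma) = \sum_J \ell_J^\circ(\gamma) = \ell_S(\gamma) = \bar\gamma - \sigma(\gamma)$, which is the second.

If $t \in S$ does not label any edge of $\gamma$, then $\ell_K(\gamma) = \ell_{K \cup \{t\}}(\gamma)$ for all $K$. So $\ell_J^\circ(\gamma) = 0$ whenever $t \in J$. This gives the third item.

Finally, the maximal subpaths of $\gamma' \gamma''$ with labels in $K$ are those of $\gamma'$ and those of $\gamma''$, except that two of them, $u'$ and $u''$, may merge. Hence $\ell_K(\gamma'\gamma'') - \ell_K(\gamma') - \ell_K(\gamma'')$ is either zero or equal to $\sigma(u') + \sigma(u'') - \sigma(u'u'')$. This takes finitely many values, and the fourth item follows.
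\end{proof}

Let $\bar\iota : C_\bullet(\B) \to C_\bullet(Y) \subseteq \E$ be the composition of $\iota$ with the projection. It is not bounded, because boxes can be large.

\begin{proposition}
\label{prop_short}
The map $\bar\iota$ is $W$-equivariantly homotopic to a bounded chain map $\Psi : C_\bullet(\B) \to \E$.
\end{proposition}

\begin{proof}
First consider the simplex $\Delta(V)$ on the marks of a single geodesic $\gamma \subseteq X_J$. For $x, y \in V$, let $\gamma_{xy}$ be the subpath from $x$ to $y$. Define a map $H : C_\bullet(\Delta(V)) \to \E_J$ of degree $1$ by $H[x, y] := h(\gamma_{xy})$, and by zero on simplices of other dimensions. Consider the chain maps
$$\Psi_t := \bar\iota - t(\partial H + H \partial) : C_\bullet(\Delta(V)) \to \E_J.$$
By Lemma \ref{lem_h} we have
$$\Psi_1[x] = \bar x, \qquad \Psi_1[x, y] = \sigma(\gamma_{xy}), \qquad \Psi_1[x, y, z] = h(\gamma_{xz}) - h(\gamma_{xy}) - h(\gamma_{yz}),$$
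and $\Psi_1$ vanishes on higher simplices. So $\Psi_1$ takes only finitely many values on simplices, as $\gamma$ and $V$ vary.

A cell of $\B$ has the form $B = x \cdot (\alpha_1 \times \cdots \times \alpha_k)$, where $x \in W$, the sets $J_i$ are pairwise orthogonal, and $\alpha_i$ is the simplex on the marks of a geodesic in $X_{J_i}$. Set
$$\Psi_t(B) := \bar x \cdot \Psi_t(\alpha_1) \cdots \Psi_t(\alpha_k),$$
$$\mathbf{H}(B) := \sum_{i=1}^k (-1)^{\dim \alpha_1 + \cdots + \dim \alpha_{i-1}} \int_0^1 \bar x \cdot \Psi_t(\alpha_1) \cdots H(\alpha_i) \cdots \Psi_t(\alpha_k) \, dt.$$
The integrands are polynomials in $t$, so these elements are rational. They do not depend on the presentation of $B$, because $\Psi_t$ and $H$ are equivariant and the product is equivariant and graded commutative. The formulas remain valid if some $\alpha_i$ is a vertex, since $\Psi_t$ is the projection and $H$ is zero on vertices. So they apply to the faces of $B$ as well.

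By the Leibniz rule, each $\Psi_t$ is a chain map and
$$\partial \mathbf{H} + \mathbf{H} \partial = - \int_0^1 \frac{d}{dt} \Psi_t \, dt = \Psi_0 - \Psi_1.$$
Now $\Psi_0 = \bar\iota$. Since $k \leq |S|$, the map $\Psi := \Psi_1$ takes finitely many values on cells, so it is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{main_cox}}

$1. \Rightarrow 2.$ Restrict the map $\beta$ of Proposition \ref{prop_box} to $C_\bullet(\Gamma)$. The composition $\iota \beta : C_\bullet(\Gamma) \to C_\bullet(X)$ is an augmentation-preserving equivariant map between free resolutions, so it induces the canonical isomorphism $H_\bullet(\Gamma) \cong H_\bullet(Y)$. The group $\Gamma$ acts trivially on $\E$. By Proposition \ref{prop_short}, we obtain a bounded chain map
$$\Psi \beta : C_\bullet(\Gamma, \R)_\Gamma \to \E \otimes \R$$
that induces the natural map $H_\bullet(Y, \R) \to H_\bullet(\E \otimes \R)$. So the image of a null class has representatives of arbitrarily small norm. In a finite-dimensional complex the boundaries form a closed subspace, hence this image is zero. \\

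$2. \Rightarrow 3.$ Let $\Omega_J := \bigsqcup_A W_J/A$, where $A$ runs over the finitely generated abelian subgroups of $\Gamma_J$. Let $\mathcal{C}_J := C_\bullet(\Omega_J)_{\Gamma_J}$. This is a complex of $Q_J$-modules, and $\mathcal{C}_S$ computes $H^\A_\bullet(\Gamma, \Q)$. For orthogonal $J$ and $J'$, the map $(xA, x'A') \mapsto xx'AA'$ and the shuffle map give a product $\mathcal{C}_J \otimes \mathcal{C}_{J'} \to \mathcal{C}_{J \cup J'}$. It is a chain map, and it is equivariant, associative, graded commutative and compatible with the maps induced by inclusions.

Send $e_s$ to $\frac12 \big( (1, s) - (s, 1) \big)$. This determines equivariant chain maps $C_\bullet(G_J) \to \mathcal{C}_J$, and we claim that they send $1$-cycles to boundaries. A closed path in $G_J$ lifts to a path from $x$ to $gx$, for some $g \in \Gamma_J$. Its image is homologous to the class of the pair $(x, gx)$. If $\omega \in \Omega_J$ is fixed by $g$, then
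$$\partial(\omega, x, gx) = (x, gx) - g \cdot (\omega, x) + (\omega, x),$$
which equals $(x, gx)$ in the coinvariants. This proves the claim.

So for $|J| \geq 2$ there is a linear map $P_J \to \mathcal{C}_J$ sending each cycle to a $2$-chain that bounds its image. By averaging, we may take it to be $Q_J$-equivariant. Taking products, we obtain a chain map $\E \to \mathcal{C}_S$. Its restriction to $C_\bullet(Y)$ comes from an augmentation-preserving equivariant chain map $C_\bullet(X) \to C_\bullet(W)$, so it induces the natural map $H_\bullet(\Gamma) \to H^\A_\bullet(\Gamma)$. The latter therefore factors through $H_\bullet(\E)$. \\

$3. \Rightarrow 1.$ This is Lemma \ref{lem_null}. \qed

\section{Special groups}
\label{s_special}

We use the following result of Haglund and Wise \cite{HW}: the fundamental group of a compact special cube complex is a retract of a finite-index subgroup of a finitely generated right-angled Artin group. Such an Artin group has finite index in a right-angled Coxeter group \cite{DJ}. So for every virtually compact special group $G$ there are groups
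\begin{equation}
\label{eq_chain}
\Gamma \leq \Gamma_0 \geq G_0 \leq G,
\end{equation}
where $\Gamma$ is as in Theorem \ref{main_cox}, the two outer inclusions have finite index, and $G_0$ is a retract of $\Gamma_0$.

\begin{proof}[Proof of Theorem \ref{main}]
Say that a group $L$ has property $(*)$ if all of its null classes map to zero in $H^\A_\bullet(L, \R)$. The group $\Gamma$ has property $(*)$ by Theorem \ref{main_cox}.

Suppose that $L' \leq L$ has finite index and property $(*)$. The transfer of a null class $z$ of $L$ is a null class of $L'$, so it vanishes in $H_\bullet^\A(L', \R)$. Pushing forward, $[L : L'] \, z$ vanishes in $H_\bullet^\A(L, \R)$. So $L$ has property $(*)$. The property also passes to retracts, because homomorphisms preserve null classes and $H^\A_\bullet$ is functorial.

By (\ref{eq_chain}), the group $G$ has property $(*)$. Together with Lemma \ref{lem_null}, this proves the second item. The image of $H^n_\A(G, \R)$ is the annihilator of the kernel of $H_n(G, \R) \to H_n^\A(G, \R)$. Since $H_n(G, \R)$ is finite-dimensional, the first item follows from Lemma \ref{lem_null} as well. Both subspaces are defined over $\Q$ because this map is.
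\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_davis}]
Take $\Gamma = [W, W]$, so that $Q = (\Z/2\Z)^S$ and $Y$ is the Davis manifold. It is aspherical, so its simplicial volume is the seminorm of $[Y] \in H_n(\Gamma, \R)$. By Theorem \ref{main_cox}, this is zero if and only if the fundamental cycle of $Y$ is a boundary in $\E$. This is a finite system of linear equations over $\Q$, which can be written down from the triangulation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_two}]
Call a class in $H_2$ \emph{toral} if it is a linear combination of images of the fundamental class of $\Z^2$ under homomorphisms. Toral classes are null, and only injective homomorphisms contribute to them. By Lemma \ref{lem_null}, it suffices to show that every null class in $H_2(G, \R)$ is toral. This property passes to finite-index overgroups and to retracts, as in the proof of Theorem \ref{main}. So we may assume that $G = \Gamma$.

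By Theorem \ref{main_cox}, we must show that a $2$-cycle $z$ of $Y$ is toral if $z = \partial c$ for some $c \in \E$. Write $c = c_0 + \sum_{|J| \geq 2} c_J$, with $c_0 \in C_3(Y)$ and
$$c_J \in \Q[Q] \otimes_{Q_J \times Q_{J^\perp}} \big( P_J \otimes C_1(G_{J^\perp}) \big).$$
The component of $\partial c$ in $\Q[Q] \otimes_{Q_J} P_J$ is zero. It is obtained by applying the boundary map of $G_{J^\perp}$ to the last factor of $c_J$. Since tensoring over a finite group is exact in characteristic $0$, the element $c_J$ is a combination of terms $q \otimes \ell \otimes \ell'$, where $\ell$ is a closed path in $G_J$ and $\ell'$ is a closed path in $G_{J^\perp}$. The boundary of such a term is the torus $q \cdot (\ell \times \ell')$ in $Y$. So $z$ is homologous in $Y$ to a combination of tori.
\end{proof}

\section{$p$-adic simplicial volume}
\label{s_padic}

The usual proof that amenable subgroups do not contribute to the simplicial volume averages over large sets. This does not make a cycle $p$-adically smaller. Instead, we use finite covers to decrease the number of simplices.

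\begin{proposition}
\label{prop_cover}
Let $G$ be a torsion-free group. Let $(G_j)$ be a descending chain of normal subgroups of finite index $d_j$, with trivial intersection. If $z \in H_n(G, \Z)$ maps to zero in $H^\A_n(G, \Z)$, then the transfer of $z$ to $G_j$ is represented by a cycle in $C_n(G, \Z)_{G_j}$ of norm $o(d_j)$.
\end{proposition}

\begin{proof}
Let $A \cong \Z^r$ be a subgroup of $G$, and $A_j := A \cap G_j$. Choose an element of minimal Euclidean norm in each coset of $A_j$, and let $F_j \subset A$ be the resulting transversal. It contains the lattice points in the interior of the Voronoi cell of $A_j$, and is contained in this cell. The cell is convex, has volume $|F_j|$, and contains a ball whose radius tends to infinity with $j$. Hence $|F_j a \setminus F_j| = o(|F_j|)$ for every $a \in A$.

Choose a representative $y_0$ of each double coset in $G_j \backslash G / A$. Since $G_j$ is normal, every $y \in G$ can be written uniquely as $\gamma y_0 f$, with $\gamma \in G_j$ and $f \in F_j$. Set $\rho_{A, j}(y) := \gamma y_0$. This map is $G_j$-equivariant, and it is the identity if $A$ is trivial. For each $a \in A$, the equality
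\begin{equation}
\label{eq_folner}
\rho_{A, j}(ya) = \rho_{A, j}(y)
\end{equation}
holds whenever $fa \in F_j$, hence for all but $o(d_j)$ of the cosets $G_j y$.

Now choose a representative $x$ of each point $\omega = xA$ of $\Omega_G$, and set $\phi_t(\omega) := \rho_{A, j}(tx)$ for $t \in G$. Then $\phi_{\gamma t} = \gamma \phi_t$ for all $\gamma \in G_j$, so we obtain a chain map
$$\Phi_j := \sum_{t \in G_j \backslash G} (\phi_t)_* : C_\bullet(\Omega_G, \Z) \to C_\bullet(G, \Z)_{G_j}.$$
On the free orbit $G \subset \Omega_G$ we have $\phi_t(g) = tg$, so there $\Phi_j$ is the transfer. By (\ref{eq_folner}), for fixed $g$ and $\omega$, the equality $\phi_t(g\omega) = \phi_{tg}(\omega)$ holds for all but $o(d_j)$ of the cosets $G_j t$. Therefore $\| \Phi_j(g\tau - \tau) \|_1 = o(d_j)$ for every $g \in G$ and every chain $\tau$.

Let $\zeta \in C_n(G, \Z)$ represent $z$. By hypothesis there is a finite expression
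$$\zeta = \partial c + \sum_k (g_k \tau_k - \tau_k)$$
in $C_n(\Omega_G, \Z)$. So $\Phi_j(\zeta) - \partial \Phi_j(c)$ represents the transfer of $z$ and has norm $o(d_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_p}]
Suppose that the classes $N[M_j]$ have integral representatives of norm $o(d_j)$. Then $N d_j \|M\| = N \|M_j\| = o(d_j)$, so $\|M\| = 0$.

Conversely, suppose that $\|M\| = 0$, and let $G := \pi_1(M)$. This group is torsion-free, and $[M] \in H_n(G, \R)$ is null because $M$ is aspherical. By Theorem \ref{main}, the image of $[M]$ in $H_n^\A(G, \Z)$ has finite order $N$. Apply Proposition \ref{prop_cover} to $z = N[M]$ and $G_j = \pi_1(M_j)$. Since the universal cover is contractible, we can assign singular simplices to tuples in $G$, equivariantly and compatibly with faces. This produces integral singular cycles $z_j$ of norm $o(d_j)$ representing $N[M_j]$.

Every integer $a$ satisfies $|a|_p \leq |a|$. So $N^{-1} z_j$ is a fundamental cycle with coefficients in $\Q_p$, of $p$-adic norm at most $|N|_p^{-1} \|z_j\|_1 = o(d_j)$. If $p \nmid N$, its coefficients lie in $\Z_p$.
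\end{proof}

We end with two questions that our method leaves open. The first concerns the finitely many exceptional primes in Theorem \ref{main_p}.

\begin{question}
Let $M$ be as in Theorem \ref{main_p}. Can the image of $[M]$ in $H_n^\A(\pi_1(M), \Z)$ be a non-zero torsion class?
\end{question}

\begin{question}
Let $M$ be as in Theorem \ref{main_p}. If $\|M_j\|_{\Q_p} = o(d_j)$ for some prime $p$, does it follow that $\|M\| = 0$?
\end{question}

\begin{thebibliography}{FLMQ21}

\bibitem[AB08]{AB} P. Abramenko and K. S. Brown. \emph{Buildings: theory and applications}. Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem[Ago13]{Agol} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves and J. Manning. \emph{Doc. Math.} 18, 2013.

\bibitem[AK79]{AK} A. V. Anisimov and D. E. Knuth. Inhomogeneous sorting. \emph{Internat. J. Comput. Inform. Sci.} 8, 1979.

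\bibitem[BFR26]{BFR} M. Bucher, S. Francaviglia and G. Rago. Angle cocycles, Euler characteristic, and simplicial volume of smooth manifolds. arXiv:2610.32342.

\bibitem[BM19]{BM} M. Bucher and N. Monod. The bounded cohomology of $\mathrm{SL}_2$ over local fields and $S$-arithmetic groups. \emph{Int. Math. Res. Not.}, 2019.

\bibitem[Bro81]{Brooks} R. Brooks. Some remarks on bounded cohomology. In \emph{Riemann surfaces and related topics}, Ann. of Math. Stud. 97, 1981.

\bibitem[Dav08]{Davis} M. W. Davis. \emph{The geometry and topology of Coxeter groups}. Princeton University Press, 2008.

\bibitem[DJ00]{DJ} M. W. Davis and T. Januszkiewicz. Right-angled Artin groups are commensurable with right-angled Coxeter groups. \emph{J. Pure Appl. Algebra} 153, 2000.

\bibitem[FF20]{FF} F. Fournier-Facio. Normed amenability and bounded cohomology over non-Archimedean fields. arXiv:2011.04075.

\bibitem[FLMQ21]{FLMQ} D. Fauser, C. L\"oh, M. Moraschini and J. P. Quintanilha. Stable integral simplicial volume of 3-manifolds. \emph{J. Topol.} 14, 2021.

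\bibitem[Fra18]{Fra} F. Franceschini. A characterization of relatively hyperbolic pairs via bounded cohomology. \emph{Groups Geom. Dyn.} 12, 2018.

\bibitem[Fri17]{Frig} R. Frigerio. \emph{Bounded cohomology of discrete groups}. Mathematical Surveys and Monographs 227, AMS, 2017.

\bibitem[FS23]{FS} R. Frigerio and A. Sisto. Central extensions and bounded cohomology. \emph{Ann. H. Lebesgue} 6, 2023.

\bibitem[Gro82]{Grom} M. Gromov. Volume and bounded cohomology. \emph{Publ. Math. IH\'ES} 56, 1982.

\bibitem[HW08]{HW} F. Haglund and D. T. Wise. Special cube complexes. \emph{Geom. Funct. Anal.} 17, 2008.

\bibitem[KL21]{KL} S. Kionke and C. L\"oh. A note on $p$-adic simplicial volumes. \emph{Glasg. Math. J.} 63, 2021. arXiv:2003.10756.

\bibitem[LMR22]{LMR} C. L\"oh, M. Moraschini and G. Raptis. On the simplicial volume and the Euler characteristic of (aspherical) manifolds. \emph{Res. Math. Sci.} 9, 2022.

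\bibitem[LMS22]{LMS} C. L\"oh, M. Moraschini and R. Sauer. Amenable covers and integral foliated simplicial volume. \emph{New York J. Math.} 28, 2022.

\bibitem[LS20]{LS} C. L\"oh and R. Sauer. Bounded cohomology of amenable covers via classifying spaces. \emph{Enseign. Math.} 66, 2020.

\bibitem[LW26]{LW} X. Lai and X. Wan. Positivity of simplicial volume and uniqueness for the twelve-vertex flag three-spheres. arXiv:2610.34743.

\bibitem[Mil24]{Mil} F. Milizia. Simplicial maps between spheres and Davis' manifolds with positive simplicial volume. arXiv:2409.08336.

\bibitem[Min01]{Min} I. Mineyev. Straightening and bounded cohomology of hyperbolic groups. \emph{Geom. Funct. Anal.} 11, 2001.

\bibitem[Mon24]{Mon} N. Monod. Flatmates and the bounded cohomology of algebraic groups. arXiv:2407.01709.

\bibitem[MY07]{MY} I. Mineyev and A. Yaman. Relative hyperbolicity and bounded cohomology. Preprint, 2007.

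\bibitem[Rol98]{Roller} M. Roller. \emph{Poc sets, median algebras and group actions}. Habilitationsschrift, Regensburg, 1998.

\bibitem[Rol09]{Rolli} P. Rolli. Quasi-morphisms on free groups. Preprint, 2009.

\end{thebibliography}

\end{document}
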